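# The topology of stable minimal hypersurfaces in $\mathbb R^{n+1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in high dimensions stability places no restriction on finitely presented fundamental groups. There is an $n_0$ such that, for $n\ge n_0$, every finitely presented group is the fundamental group of a complete oriented stable minimal hypersurface immersed in $\mathbb R^{n+1}$. Moreover, every finite connected complex is a homotopy retract of such a hypersurface of large enough dimension. The examples are built from self-shrinkers joined by many catenoidal necks.

## 1. Introduction

We study the topology of complete stable minimal hypersurfaces $M^n$ in $\mathbb R^{n+1}$. Hypersurfaces are connected, oriented and immersed, and stability means that $\int_M|A|^2\phi^2\le\int_M|\nabla\phi|^2$ for all compactly supported $\phi$. In low dimensions $M$ must be a hyperplane. This is due to Fischer-Colbrie–Schoen [FS], do Carmo–Peng [DP] and Pogorelov [Po] for $n=2$, to Chodosh–Li [CL] for $n=3$, to Chodosh–Li–Minter–Stryker [CLMS] for $n=4$, to Mazet [Ma] for $n=5$, and to Hong–Li–Wang [HLW] for $n=6$.

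For $n\ge7$ there are non-flat examples, and one asks which topological types can occur. Two obstructions are classical. Schoen and Yau [SY] restricted the fundamental group of a compact domain in $M$ with simply connected boundary. Cao, Shen and Zhu [CSZ] proved that $M$ has only one end (see [LW] for finite index). Both results have counterparts for complete manifolds of positive Ricci curvature, where every finitely generated subgroup of $\pi_1$ is virtually nilpotent. The standard examples fit this comparison. They are the Hardt–Simon smoothings [HS] of minimizing cones, whose links are isoparametric or come from an ordinary differential equation (see [Cu] and [Zh] for recent families). We know of no earlier example with non-abelian fundamental group.

Our main result shows that the comparison fails completely.

**Theorem 1.** *There is an integer $n_0$ such that, for every $n\ge n_0$, every finitely presented group is the fundamental group of a complete oriented stable minimal hypersurface immersed in $\mathbb R^{n+1}$.*

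The dimension does not depend on the group, and the proof covers all recursively presented groups. We deduce Theorem 1 from a statement about homotopy types.

**Theorem 2.** *Let $X$ be a finite connected complex. For all large $n$ there are a complete oriented stable minimal hypersurface $M^n$ immersed in $\mathbb R^{n+1}$ and maps $X\to M\to X$ which induce isomorphisms on $\pi_1$ and whose composition is homotopic to the identity.*

In particular, all homology and homotopy groups of $X$ are retracts of those of $M$, and the cohomology ring of $X$ is a subring of that of $M$. The examples belong to the class considered in [SY] and [CSZ], but they are not embedded and not proper. We make no claim about area-minimizing hypersurfaces, and we do not estimate $n_0$.

The proof has two parts. First we build a hypersurface of $\mathbb R^{k+1}$ with complicated topology which satisfies nearly the self-shrinker equation. We start from a closed hypersurface $N$ that is far from satisfying it, and cancel the error by the fluxes of a dense array of small necks. Each neck leads to a copy of one fixed compact shrinker $T$. That copy passes the force on to further necks, which end orthogonally on hyperplanes through the origin. Reflection in these hyperplanes gives a complete hypersurface. In the second part we add $q+1$ rotationally symmetric variables and obtain a complete minimal hypersurface. Its curvature is bounded independently of $q$, and this forces stability when $q$ is large.

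Several ingredients are borrowed. The analysis of a single neck follows the pattern of Fakhi–Pacard [FP]. The use of many necks to balance a surface comes from doubling constructions such as [KY]. Shrinkers of the type of $T$ were found by McGrath [Mc]. The replacement of time by the radius of a high-dimensional sphere is in the spirit of Ilmanen [Il] and Perelman [Pe, §6]. That equivariant minimal cones may become stable in high dimensions goes back to Hsiang–Sterling [HSt].

Finally, the construction has a consequence for harmonic functions. The proof in [CSZ] rests on the theorem of [SY] that harmonic functions of finite energy on $M$ are constant. On area-minimizing boundaries, bounded harmonic functions are constant as well [BG]. Stability does not suffice for this.

**Theorem 3.** *For $n\ge n_0$ there is a simply connected complete stable minimal hypersurface immersed in $\mathbb R^{n+1}$ which carries a non-constant bounded harmonic function.*

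## 2. The Proof

We begin with some notation. Fix $\alpha\in(0,1)$. For a hypersurface $S\subset\mathbb R^{k+1}$ with unit normal $\nu$ and a function $f$ on $\mathbb R^{k+1}$, put $H=\operatorname{div}_S\nu$ and $\mathcal H_f=H-\nabla f\cdot\nu$. We use the weights
$$f_\infty=\frac{|x|^2}4,\qquad f_q=q\log\frac{1+|x|^2/8q}{1-|x|^2/8q}+k\log\Big(1+\frac{|x|^2}{8q}\Big),$$
and write $\mathcal H_q$ for $\mathcal H_{f_q}$. Then $f_q\to f_\infty$ smoothly on compact sets, and $\mathcal H_\infty=0$ is the self-shrinker equation. The linearization of $-\mathcal H_\infty$ on normal graphs is
$$\mathcal L=\Delta-\tfrac12x^{T}\cdot\nabla+|A|^2+\tfrac12 .$$
It is self-adjoint for the measure $e^{-f_\infty}dA$. On a shrinker, $h=x\cdot\nu$ satisfies $\mathcal Lh=h$.

The meaning of $f_q$ is as follows. Put $P=x/(1-|x|^2/8q)$ and consider the cone
$$\big\{\big(|z|P/\sqrt{2q},\,z\big):\ x\in S,\ z\in\mathbb R^{q+1}\setminus\{0\}\big\}\subset\mathbb R^{k+q+2}.\tag{1}$$
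Stereographic projection shows that the volume of its link is a constant times $\int_Se^{-f_q}$. So the cone is minimal exactly when $\mathcal H_q(S)=0$.

Fix a smooth radial function $\chi_0$ on $\mathbb R^k$ which is $1$ near $\{|y|\le1\}$ and $0$ near $\{|y|\ge2\}$. Let
$$\beta=\Delta(\chi_0|y|^{2-k})/(k-2)\quad\text{for }|y|\ge1,\qquad\beta=0\quad\text{for }|y|\le 1 .$$
Then $\int\beta=|S^{k-1}|$. For a point $a$ of a hypersurface we define $\beta_{a,r}=r^{-k}\beta(y/r)$ near $a$, where $y$ is the projection of $x-a$ to the tangent plane at $a$.

From now on $k=2m-1$ with $m$ large.

**Lemma 1.** *For large $m$ there is a closed curve $\mathsf c$ in the open quadrant such that*
$$T=\{(x',x'')\in\mathbb R^m\times\mathbb R^m:(|x'|,|x''|)\in\mathsf c\}$$
*is a self-shrinker, and $\mathsf c-\sqrt{2m-2}\,(1,1)$ tends smoothly to the unit circle as $m\to\infty$. The set $\Gamma=\{h=0\}$ consists of two copies of $S^{m-1}\times S^{m-1}$, and $dh\neq0$ on $\Gamma$. On each component of $T\setminus\Gamma$, the operator $\mathcal L$ has no Dirichlet kernel.*

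**Proof**: Let $\varepsilon=(2m-2)^{-1/2}$, and write points of the quadrant as $r_i=\varepsilon^{-1}+\xi_i$, $i=1,2$. The shrinker equation for a curve with curvature $\kappa$ is
$$\kappa=\sum_i\nu_i\,\xi_i\,\frac{1+\varepsilon\xi_i/2}{1+\varepsilon\xi_i}.$$
For $\varepsilon=0$ the circle $\xi=(\cos\varphi,\sin\varphi)$ is a solution. Its linearized operator $\partial_\varphi^2+2$ is invertible on periodic functions, so the implicit function theorem gives $\mathsf c$. Since $\varepsilon h\to\sqrt2\cos(\varphi-\pi/4)$ smoothly, $h$ has two simple zeros on $\mathsf c$. They cut $\mathsf c$ into two arcs whose lengths tend to $\pi$.

Suppose that a Dirichlet kernel exists over one of the arcs $I$, for a sequence $m\to\infty$. Separating variables with spherical harmonics of degrees $l_1,l_2$, we get $\psi\ne0$, vanishing on $\partial I$, with
$$\mathcal L_0\psi=V\psi,\qquad V=\sum_i\frac{l_i(l_i+m-2)}{r_i^2}=\sum_i\frac{l_i/2+l_i(l_i-1)\varepsilon^2}{(1+\varepsilon\xi_i)^2}.$$
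Here $\mathcal L_0$ is the restriction of $\mathcal L$ to invariant functions, and it tends to $\partial_\varphi^2+2$. Its second Dirichlet eigenvalue on $I$ tends to $-2$, and $V\ge0$. Hence $\psi$ is the first eigenfunction of $\mathcal L_0-V$ and has one sign. Pairing with $h$ gives
$$\int_I(V-1)\,h\psi=0,$$
where the measure is the one for which $\mathcal L_0$ is self-adjoint.

Thus $V-1$ vanishes somewhere, which forces $l_1+l_2=2$. Then $V-1=-\varepsilon(l_1\xi_1+l_2\xi_2)+O(\varepsilon^2)$. After normalization, $h$ and $\psi$ both tend to $\cos(\varphi-\pi/4)$, and the measure tends to $d\varphi$. The limit identity is
$$\int(l_1\cos\varphi+l_2\sin\varphi)\cos^2(\varphi-\pi/4)\,d\varphi=0,$$
taken over a half circle on which $\cos(\varphi-\pi/4)$ has one sign. But this integral equals $\pm4\sqrt2/3$. q.e.d.

Fix such an $m$. Let $\hat T$ be the double cover of $T$ in which $\mathsf c$ is run through twice. The preimage of $\Gamma$ has four components and cuts $\hat T$ into four regions. The *meridian* is the closed curve of $\hat T$ on which $x'$ and $x''$ are positive multiples of the first basis vector. Let $\Gamma'\subset\hat T$ be the part of the preimage of $\Gamma$ where $x'_1<0$. Its closure misses the meridian.

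**Lemma 2.** *There are points $a_1,\dots,a_J\in\Gamma'$, a neighborhood $U$ of these points, and a constant $C$ with the following property. For small $r$ and every $p$ on the meridian there is a linear map $g\mapsto(w,\tau)\in C^{2,\alpha}(\hat T)\times\mathbb R^J$ such that*
$$\mathcal Lw=g+\sum_j\tau_j\beta_{a_j,r},\qquad w(p)=0,\quad\nabla w(p)=0,$$
$$\|w\|_{C^{2,\alpha}}\le C_r\|g\|_{C^\alpha},\qquad|\tau|\le C[g].$$
*Here $[g]$ is the supremum of $|\int gG|$ over all $G$ with $\|G\|_{L^1}+\|G\|_{C^1(U)}\le1$. The constants do not depend on $p$, and $C$ does not depend on $r$.*

**Proof**: Let $\Pi$ be the orthogonal projection onto $\ker\mathcal L$, and let $\mathcal G$ be the Green operator, so that $\mathcal L\mathcal G=I-\Pi$. Let $J_p$ denote the $1$-jet at $p$. For $w_0\in\ker\mathcal L$ and a finite combination $\mu$ of point masses in $\Gamma'$, set
$$\mathcal A_p(w_0,\mu)=\big(\Pi\mu,\ J_p(w_0+\mathcal G\mu)\big).$$

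We claim that $\mathcal A_p$ is onto. Otherwise a nonzero pair $(w_1,\ell)$ annihilates its image, where $w_1\in\ker\mathcal L$ and $\ell$ is a distribution of order at most one supported at $p$. Then $\ell$ vanishes on $\ker\mathcal L$. The integrable function $G=w_1+\mathcal G\ell$ satisfies $\mathcal LG=\ell$ and vanishes on $\Gamma'$.

The closure of one of the four regions misses $p$. Since $G$ is real analytic away from $p$, it vanishes on the whole boundary of that region. By Lemma 1 it vanishes in the region, and hence on $\hat T\setminus\{p\}$. So $\ell=0$ and $w_1=0$, which proves the claim.

Surjectivity is an open condition in $p$, and the meridian is compact. Hence finitely many points $a_j$ suffice for all $p$, and the right inverses are uniformly bounded. Replacing the point masses by suitable fixed multiples of $\beta_{a_j,r}$ changes $\mathcal A_p$ by $O(r)$. We may therefore choose $(w_0,\tau)$, linearly in $g$, so that $F=g+\sum\tau_j\beta_{a_j,r}$ satisfies
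$$\Pi F=0,\qquad J_p(w_0+\mathcal GF)=0.$$
The size of $(w_0,\tau)$ is at most $C(|\Pi g|+|J_p\mathcal Gg|)\le C[g]$. Take $w=w_0+\mathcal GF$ and apply the Schauder estimates. q.e.d.

Next we join two nearly parallel sheets by a neck. In Euclidean coordinates $(y,y_0)\in\mathbb R^k\times\mathbb R$, let $\mathcal C=\{y_0=\pm\Phi(|y|),\ |y|\ge1\}$ be the catenoid. There is a constant $c>0$ with
$$\Phi(|y|)=c-\frac{|y|^{2-k}}{k-2}+O(|y|^{4-3k}).$$
Its normal points up on the upper end and down on the lower end. In the same way, we orient the graph of $u_+$ upward and the graph of $u_-$ downward.

**Lemma 3.** *Given $K$, there are $\eta_0$ and $C$ with the following property. Let $f$ have $C^3$ norm at most $K$ on the unit ball. Let $0<\delta\le\theta$ and $r_\pm>0$ satisfy*
$$\eta:=\sum_\pm\Big(\frac\delta{r_\pm}+\frac{\theta r_\pm}\delta\Big)\le\eta_0 .$$
*Let $u_\pm$ be functions on $\{|y|\le3r_\pm\}$ with*
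$$u_\pm(0)=\pm c\delta,\qquad|\nabla u_\pm(0)|\le\theta,\qquad\sup|\nabla^2u_\pm|+r_\pm^\alpha[\nabla^2u_\pm]_\alpha\le K.$$
*Then there are a neck of class $C^{2,\alpha}$, modelled on $\delta\mathcal C$ and agreeing with the two graphs near $|y|=2r_\pm$, a vector $\mathbf d\in\mathbb R^k$, and functions $D_\pm$ supported in $\{r_\pm<|y|<2r_\pm\}$, such that:*

(a) $\|\delta^{1-k}r_\pm^kD_\pm(r_\pm\,\cdot)-\beta\|_{C^\alpha}\le C\eta$;

(b) $|\mathbf d-(\nabla u_+(0)-\nabla u_-(0))|\le C(\delta+\eta\theta)$;

(c) *if $\mathbf d=0$ and $\mathcal H_f(\operatorname{graph}u_\pm)+D_\pm=0$ for $|y|\le2r_\pm$, then $\mathcal H_f=0$ on the neck.*

*These objects depend continuously on $\delta$ and on $f,u_\pm$ in the $C^2$ topology. If $f$ is even in $y_0$, $r_+=r_-$ and $u_-=-u_+$, then the neck is symmetric about $\{y_0=0\}$.*

**Proof**: Note that $r_\pm\le\eta$ and $\theta\le\eta^2$. Let $C^{j,\alpha}_\gamma$ be the scale-invariant Hölder space of functions of order $|y|^\gamma$ on $\mathcal C$.

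Each end is asymptotically flat, and $3-k$ lies in the interval $(2-k,0)$, which contains no indicial root. Hence the Jacobi operator $C^{2,\alpha}_{3-k}\to C^{0,\alpha}_{1-k}$ is Fredholm, and its kernel and cokernel are the decaying Jacobi fields (compare [FP]). These are spanned by the horizontal components $\nu_1,\dots,\nu_k$ of $\nu$, as separation of variables shows:

- In degree $0$, the solutions $\nu_0$ and $x\cdot\nu$ have limits $(1,-1)$ and $(c,c)$ at the two ends.
- In degree $1$, the other solutions come from rotations and grow linearly.
- In higher degrees, divide by the nowhere vanishing radial factor of $\nu_1$ and use the maximum principle.

Choose a vector field $\Xi$ along $\mathcal C$ that has the symmetries of $\mathcal C$, satisfies $\Xi\cdot\nu>0$, and equals $\pm\partial_{y_0}$ on the ends $|y|\ge2$. Let $\mathcal C_v$ be the image of $x\mapsto x+v\Xi$, and put $Lv=(\Delta+|A|^2)((\Xi\cdot\nu)v)$. Choose functions $\psi_i$ supported in $|y|<2$, even in $y_0$, with $\int\psi_i\nu_j=|S^{k-1}|\delta_{ij}$. Then
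$$(v,\mathbf d)\mapsto Lv+\textstyle\sum\mathbf d_i\psi_i$$
has a bounded right inverse that commutes with the reflection in $y_0$.

Dilate by $1/\delta$, and let $\mathcal H$ be the weighted mean curvature for $f(\delta\,\cdot)$. Let $\zeta$ be a cutoff which is $0$ for $|y|\le2$ and $1$ for $|y|\ge3$. On the two ends set
$$W=\pm\zeta\,\frac{u_\pm(\delta y)-u_\pm(0)}\delta,\qquad W_1=\pm\zeta\,\nabla u_\pm(0)\cdot y .$$
Let $\chi$ be a cutoff which is $1$ for $|y|\le2r_\pm/\delta$ and is supported in $|y|<3r_\pm/\delta$. We solve
$$Lv+\sum\mathbf d_i\psi_i=\chi\,\mathcal N(v),\qquad\mathcal N(v)=\mathcal H(\mathcal C_{W+v})-\zeta\,\mathcal H(\delta^{-1}\operatorname{graph}u_\pm)+Lv,\tag{2}$$
where the two curvatures are compared at the same $y$. We claim that, for $v,v'$ of norm $O(\theta)$,
$$\|\chi(\mathcal N(0)+LW_1)\|_{C^{0,\alpha}_{1-k}}\le C(\delta+\theta^2),\qquad\|\chi(\mathcal N(v)-\mathcal N(v'))\|_{C^{0,\alpha}_{1-k}}\le C\eta\|v-v'\|_{C^{2,\alpha}_{3-k}}.\tag{3}$$

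On $|y|\le3$ this follows from Taylor's formula. On the upper end, write the mean curvature of a graph as $-a^{ij}(\nabla g)g_{ij}$, where $a^{ij}$ is smooth and even. Then $a^{ij}(\nabla\Phi)\Phi_{ij}=0$, and $\mathcal N(0)$ equals
$$-\big(a^{ij}(\nabla\Phi+\nabla W)-a^{ij}(\nabla\Phi)\big)\Phi_{ij}-\big(a^{ij}(\nabla\Phi+\nabla W)-a^{ij}(\nabla W)\big)W_{ij}+O\big(\delta|\nabla\Phi|+\delta^2|\Phi-c|\big).$$
We have $|\nabla\Phi|\le C|y|^{1-k}$, $|\nabla^2W|\le C\delta$, $|\nabla(W-W_1)|\le C\delta|y|$ and $\delta|y|\le3\eta$. So the first term is $-LW_1+O((\delta+\theta^2)|y|^{1-k})$, and the other terms are $O(\delta|y|^{1-k})$.

The derivative of $\mathcal N$ in $v$ is a linear operator whose coefficients of order $2$, $1$ and $0$ are $O(\eta)$, $O(\eta|y|^{-1})$ and $O(\eta|y|^{-2})$. The same bounds hold for the scaled Hölder norms, and on the lower end. This proves (3).

Since $LW_1=O(\theta|y|^{1-2k})$, the contraction principle gives a solution of (2) with $\|v\|+|\mathbf d|\le C\theta$. It is the unique fixed point in this ball. Continuity follows from uniqueness and the Arzelà–Ascoli theorem, and symmetry follows from uniqueness.

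On both ends $\nu_i\sim-y_i|y|^{-k}$, so Green's formula gives
$$-\int\nu_iLW_1=|S^{k-1}|\big(\partial_iu_+(0)-\partial_iu_-(0)\big).$$
Pairing (2) with $\nu_i$ and using (3) proves (b).

Now return to the original scale. For $|y|\ge3\delta$ the surface consists of the graphs of $u_\pm\pm v_\pm$, where $v_\pm=\delta(\Phi-c+v)(y/\delta)$. On $r_\pm\le|y|\le2r_\pm$ we have
$$v_\pm=-\frac{\delta^{k-1}|y|^{2-k}}{k-2}+O(\eta\,\delta^{k-1}r_\pm^{2-k})$$
in the scaled $C^{2,\alpha}$ norm. Define the neck by replacing $v_\pm$ with $\chi_0(y/r_\pm)v_\pm$. On the annulus, let $D_\pm$ be the weighted mean curvature of the neck minus that of the graph of $u_\pm$.

By (2), $D_\pm$ vanishes near the inner boundary of the annulus. It equals $-\Delta(\chi_0v_\pm)$ up to an error $O(\eta\delta^{k-1}r_\pm^{-k})$, which gives (a). Finally, the hypotheses of (c) say that the graphs have $\mathcal H_f=0$ for $|y|\le r_\pm$. So (c) follows from (2) and the definition of $D_\pm$. q.e.d.

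Suppose that one of the two sheets already carries a normal $\nu$. We give the neck the *flux* $t=\pm\delta^{k-1}$ on that sheet, with the plus sign if $\nu$ is the orientation used in Lemma 3. We call $F=(\operatorname{sign}t)D$ its *force* on the sheet. By (a), $F$ is approximately $t\beta_{a,r}$, where $a$ is the position of the neck. By (c), necks placed in disjoint balls give an exact solution as soon as all the vectors $\mathbf d$ vanish and each sheet satisfies
$$\mathcal H_q(\text{sheet})+\sum F=0.\tag{4}$$

**Lemma 4.** *Let $N\subset\mathbb R^{k+1}$ be a closed two-sided hypersurface. Suppose that for each $p\in N$ there is a copy $T_p$ of $\hat T$, moved by an element of $O(k+1)$, which is tangent to $N$ at $p$ and has $p$ on its meridian.*

*Then there is a compact manifold $L_0$, obtained from $N$ by taking the connected sum with finitely many copies of $\hat T$ and removing disjoint open balls from these copies, with the following property. For all large $q$ it has a two-sided immersion with $\mathcal H_q=0$. Each boundary component lies in a hyperplane through the origin, and the immersion extends smoothly by reflection in this hyperplane. The area, the position vector, the second fundamental form and its derivatives are bounded independently of $q$.*

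**Proof**: We use three small parameters $r$, $t_0$, $s$ and the large parameter $q$, chosen in this order. Put $\delta_0=t_0^{1/(k-1)}$.

*Step 1: the unknowns.* Let $\{x_i\}$ be a maximal $20s$-separated subset of $N$. Choose points $p_i^\pm$ at distance $5s$ from $x_i$ in opposite directions, and let $\mathcal P$ be the set of all these points. On $\hat T$, let $a_j^+=a_j$, and choose $a_j^-\in\Gamma'$ at distance $10r$ from $a_j$. On $N$ we use the norms
$$\|g\|_{0,s}=\sup|g|+s^\alpha[g]_\alpha,\qquad\|w\|_{2,s}=s^{-2}\sup|w|+s^{-1}\sup|\nabla w|+\|\nabla^2w\|_{0,s}.$$
With constants $C_1,C_2,\Lambda$ to be chosen, the unknowns are:

- a function $w$ on $N$ with $\|w\|_{2,s}\le C_1$, and numbers $|\tau_i|\le C_1$;
- for each $p\in\mathcal P$, a vector $b_p\in\mathbb R^k$ with $|b_p|\le s$;
- for each $p\in\mathcal P$, a function $w_p$ on $T_p$ with zero $1$-jet at $p$ and $\|w_p\|_{C^{2,\alpha}}\le C_2t_0$, numbers $|\tau_{p,j}|\le t_0/2$, and vectors $|b^\pm_{p,j}|\le\Lambda\delta_0$.

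They form a convex set $\mathcal K$, which is compact in the $C^2$ topology. We shall define a continuous map $\mathcal K\to\mathcal K$ whose fixed points solve the problem.

*Step 2: the necks on $N$.* The main sheet is the normal graph of $w$. Let $\omega:\mathbb R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Put $\omega_i=\omega(\tau_i)$, and assign to $p_i^\pm$ the fluxes
$$t_i^+=s^k(\omega_i\tau_i+2)\ge s^k,\qquad t_i^-=s^k((1-\omega_i)\tau_i-2)\le-s^k.$$
The corresponding sizes $\delta=|t|^{1/(k-1)}$ are comparable to $s^{k/(k-1)}$.

At $p\in\mathcal P$, take the normal line of $N$ as the $y_0$-axis. Direct it according to the sign of the flux, and place the origin so that the main sheet is a graph $u_-$ with $u_-(0)=-c\delta$.

The sheet over $T_p$ is the normal graph of $w_p+j_p$. Here $j_p$ is a linear combination of $k+1$ fixed smooth functions whose $1$-jets at $p$ form a basis. It is chosen so that this sheet is a graph $u_+$ with
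$$u_+(0)=c\delta,\qquad\nabla u_+(0)-\nabla u_-(0)=b_p .$$
Thus $\|j_p\|_{C^3}=O(s)$.

Apply Lemma 3 with $r_-=s$, $r_+=\sqrt s$ and $\theta$ a fixed multiple of $s$. Then $\eta\to0$ as $s\to0$. We set $b_p'=b_p-\mathbf d$. By (b), $|b_p'|=o(s)$. By (a), the force on the sheet over $T_p$ has $C^\alpha$ norm $O(s^{(k-\alpha)/2})$.

*Step 3: the necks that end on hyperplanes.* On the sheet over $T_p$, assign the flux $t_0+\tau_{p,j}$ to $a_j^+$ and the flux $-t_0$ to $a_j^-$. The sizes $\delta$ lie between $\delta_0/2$ and $2\delta_0$.

Consider one of these points, with its flux $t$ and its vector $b$. At a nearby point $x$ of the sheet, take an orthonormal frame with last vector $(\operatorname{sign}t)\nu$, depending smoothly on the point and the tangent plane. Rotate the frame slightly so that the sheet has slope $b/2$ at $x$. Call the new last vector $e_0$, and put the origin of the coordinates at $x-c\delta e_0$.

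The hyperplane $\{y_0=0\}$ passes through $0\in\mathbb R^{k+1}$ exactly when $x\cdot e_0=c\delta$. Let $x$ move on the sheet over the copy of $\mathsf c$ through $a_j^\pm$. Along this curve $x\cdot e_0$ is $C^1$-close to $\pm h$, which has a simple zero. So there is a unique nearby solution $x$. It depends continuously on the unknowns, and tends to $a_j^\pm$ as $t_0,s\to0$.

In these coordinates the sheet is a graph $u_+$, and $f_q$ is even in $y_0$. Apply Lemma 3 with $u_-=-u_+$, $r_\pm=r$ and $\theta=\Lambda\delta_0$, and keep the upper half of the symmetric neck. The constant $C$ of that lemma depends here only on $T$. We take $\Lambda=4C+2$. Once $\delta_0\le r^2$, we have $\eta\le C'r$ with $C'$ depending only on $T$. So for small $r$, (b) shows that $b'=b-\mathbf d$ satisfies $|b'|\le\Lambda\delta_0$.

*Step 4: the equation on $T_p$.* Let $\mathcal H_q(v)$ denote the weighted mean curvature of the normal graph of $v$. Put
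$$g_p=\mathcal H_q(w_p+j_p)+\mathcal Lw_p+\sum F-\sum_j\tau_{p,j}\beta_{a_j^+,r},$$
where $\sum F$ runs over all necks on this sheet. Let $(w_p',\tau'_{p,j})$ be the solution given by Lemma 2 for $g_p$.

By Steps 2 and 3, for $t_0$ small in terms of $r$,
$$g_p=t_0\sum_j(\beta_{a_j^+,r}-\beta_{a_j^-,r})+g'+g''.$$
The function $g'$ is supported within distance $3r$ of the points $a_j^\pm$, and satisfies $|g'|\le Ct_0r^{1-k}$ and $\|g'\|_{C^\alpha}\le C_rt_0$. The function $g''$ has $C^\alpha$ norm $O((C_2t_0)^2)+o(1)$, where $o(1)$ refers to $s\to0$ and $q\to\infty$.

Since $a_j^+$ and $a_j^-$ are at distance $10r$, the first two terms contribute at most $Crt_0$ to $[g_p]$. Choose $r$ small, then $C_2$ large in terms of $r$, and then $t_0$ small. For small $s$ and large $q$, Lemma 2 gives
$$|\tau'_{p,j}|\le t_0/2,\qquad\|w_p'\|_{C^{2,\alpha}}\le C_2t_0 .$$

*Step 5: the equation on $N$.* Put $\beta_i=s^k\big(\omega_i\beta_{p_i^+,s}+(1-\omega_i)\beta_{p_i^-,s}\big)$ and
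$$g=-\mathcal H_q(w)-\Delta w-\sum F+\sum_i\tau_i\beta_i .$$
For fixed $C_1$, Lemma 3(a) and the bounds on $w$ give
$$g=-\mathcal H_q(N)-2s^k\sum_i(\beta_{p_i^+,s}-\beta_{p_i^-,s})+o(1)\qquad(s\to0)$$
in the norm $\|\cdot\|_{0,s}$. Hence $\|g\|_{0,s}\le C_0$ for small $s$, with $C_0$ independent of $C_1$. We define $(w',\tau')$ by
$$-\Delta w'+\sum_i\tau_i'\beta_i=g,\qquad\tau_i'=s^{-k-2}\int_Nw'\beta_i .\tag{5}$$

To solve (5), multiply the metric by $s^{-2}$ and put $v=s^{-2}w'$. The equation becomes
$$-\Delta v+\sum_i\Big(\int v\beta_i\Big)\beta_i=g.$$
The rescaled manifolds have uniformly bounded geometry, and balls of radius $R$ have volume at most $CR^k$. The balls of radius $25$ about the $x_i$ cover $N$ with bounded overlap. Each $\beta_i$ is bounded and has integral close to $|S^{k-1}|$. So the Poincaré inequality on these balls gives
$$\int|\nabla v|^2+\sum_i\Big(\int v\beta_i\Big)^2\ge c_0\int v^2\tag{6}$$
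with $c_0>0$ independent of $s$. In particular (5) has a unique solution.

Let $d$ be the distance from any given point. Test the equation with $e^{-2\epsilon d}v$, and apply (6) to $e^{-\epsilon d}v$. The commutator terms are at most $C\epsilon\int e^{-2\epsilon d}v^2$. For a small fixed $\epsilon$ we obtain
$$\int e^{-2\epsilon d}v^2\le C\int e^{-2\epsilon d}g^2\le C\sup g^2 .$$
This bounds all the numbers $\int v\beta_i$ and the local $L^2$ norms of $v$. The interior Schauder estimates then give
$$\|w'\|_{2,s}+\max_i|\tau_i'|\le C\|g\|_{0,s}\le CC_0 .$$
We take $C_1=CC_0$.

*Step 6: the fixed point.* Fix $s$ small. For all large $q$, passing to the primed quantities maps $\mathcal K$ into itself. The map is continuous, by Lemma 3 and the uniform Hölder bounds. By Schauder's theorem it has a fixed point. At a fixed point all the vectors $\mathbf d$ vanish, and Steps 4 and 5 reduce to (4). Inserting the necks therefore gives a $C^{2,\alpha}$ immersion of $L_0$ with $\mathcal H_q=0$.

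The necks of Step 3 are symmetric, so the immersion extends by reflection. It is two-sided, because each $T_p$ is joined to $N$ by a single neck. All neck sizes are bounded below independently of $q$, so the immersions have uniform $C^{2,\alpha}$ bounds. Elliptic regularity gives the remaining bounds. q.e.d.

We now pass from these hypersurfaces to complete minimal ones.

**Lemma 5.** *Let $L_0$ be as in Lemma 4, and let $L$ be its double. Let $L'$ be the covering of $L$ given by a subgroup of $\pi_1(L_0)$. For large $q$, the manifold $M=L'\times\mathbb R^{q+1}$ has a complete two-sided minimal immersion in $\mathbb R^{k+q+2}$, and there is a positive function $u$ on $M$ with $\Delta u+|A|^2u\le0$.*

**Proof**: Replace the immersion $x$ by $P$, as in (1). Successive reflections extend $P$ and its normal $\nu$ to the universal cover of $L$. The extension is equivariant under a homomorphism $\pi_1(L)\to O(k+1)$ which is trivial on $\pi_1(L_0)$. Hence $P$ and $\nu$ are defined on $L'$.

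The metric, the second fundamental form, $|P|^2$, $P\cdot\nu$ and the tangential part of $P$ are invariant, so they are defined on the closed manifold $L$. So is $\mathcal L$. These objects have bounded geometry uniformly in $q$, and the constants below do not depend on $q$.

*Step 1: the equation.* Let $\rho=|z|$ and $\lambda=(1+\rho^2/2q)^{1/2}$. Put $\sigma=\lambda'$ and $\sigma_1=\lambda\lambda''$. Then
$$0\le(2q)^{-1/2}-\sigma\le(2q)^{-1/2}\lambda^{-2},\qquad\sigma_1=\frac1{2q\lambda^2}.\tag{7}$$
For a function $w$ on $L\times[0,\infty)$ define
$$D_0w=\frac{q\lambda^2}\rho w_\rho,\qquad D_1w=\lambda w_\rho,\qquad D_2w=\lambda^2w_{\rho\rho}.$$
Thus $D_0+D_2=\lambda^2\Delta_z$ on radial functions.

We look for an immersion of the form $(\lambda Y,z)$ with $Y=P+w\nu$. Let $\mathbf n$ be the unit normal of $Y(\cdot,\rho)$. Let $(G^{ab})$ be the inverse of the Gram matrix of the vectors $(\sigma Y+(D_1w)\nu,1)$ and $(Y_i,0)$, with indices $0$ and $i=1,\dots,k$. The mean curvature vanishes exactly when
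$$\mathcal E(w):=\Big[G^{ij}Y_{ij}+2G^{i0}\partial_i\big((D_1w)\nu\big)+G^{00}\big(\sigma_1Y+(2\sigma D_1w+D_2w)\nu\big)+\tfrac12Y+(D_0w)\nu\Big]\cdot\mathbf n=0 .$$

This is an equation on $L\times[0,\infty)$. Its left side is a smooth function of the point of $L$, of $(\sigma,\sigma_1)$, and of
$$w,\ \nabla w,\ \nabla^2w,\ D_1w,\ \nabla D_1w,\ D_2w,\ D_0w .$$
It has two properties that we need:

- For $\sigma=\sigma_1=0$, its linearization at $w=0$ is $\mathcal L+\lambda^2\Delta_z$.
- For $w=0$ and $(\sigma,\sigma_1)=((2q)^{-1/2},0)$ it vanishes, because the cone (1) is minimal.

By (7), $\mathcal E(0)$ and all its derivatives along $L$ are $O(q^{-1/2}\lambda^{-2})$.

*Step 2: the linear problem.* Write the eigenvalue equation as $\mathcal L\phi=\mu\phi$. The eigenvalues are uniformly bounded above, and a uniformly bounded number of them exceed $-1$. So we can choose $\gamma\in[\frac12,\frac32]$ such that $\gamma/2$ is at distance at least $c_1>0$ from the spectrum.

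Let $\Pi_0$ be the spectral projection for $\mu>-1$, and $\Pi_j$ the one for $4^{j-1}\le-\mu<4^j$, $j\ge1$. For $l>0$, the norm $\sup_j2^{jl}\|\Pi_jv\|_{L^2}$ is uniformly equivalent to that of the Besov space $B^l_{2,\infty}(L)$. For $l>k/2$ this space embeds in $C^0$, is an algebra, and is preserved by smooth compositions [RS]. Put
$$|v|_l=\operatorname*{ess\,sup}_\rho\ \lambda^\gamma\|v(\cdot,\rho)\|_{B^l_{2,\infty}},\qquad\|w\|=|w|_{k+2}+|D_1w|_{k+1}+|D_2w|_k+|D_0w|_k,$$
for functions $w$ that are $C^{1,1}$ in $z$. We claim that $\mathcal L+\lambda^2\Delta_z$ has a right inverse $g\mapsto w$ with $\|w\|\le C|g|_k$. The proof uses the identity
$$\lambda^2\Delta_z\lambda^{-\gamma'}=\big(-\gamma'/2+O(1/q)\big)\lambda^{-\gamma'},\tag{8}$$
which holds for bounded $\gamma'$.

First let $g$ take values in a finite-dimensional spectral subspace on which $\mu\le\gamma/2-\kappa$, with $\kappa\ge c_1$. Write $|\cdot|$ for the $L^2(L)$ norm. Solve the equation on large balls in $z$ with zero boundary values. Kato's inequality gives
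$$\lambda^2\Delta_z|w|+(\gamma/2-\kappa)|w|\ge-|g|.$$
By (8) and the maximum principle, $\lambda^\gamma|w|\le2\kappa^{-1}\sup\lambda^\gamma|g|$. We then let the balls exhaust $\mathbb R^{q+1}$.

Next consider one of the finitely many eigenvalues $\mu\ge\gamma/2+c_1$. Let $\psi$ be the regular radial solution of $\lambda^2\Delta_z\psi+\mu\psi=0$ with $\psi(0)=1$. By (8), $\lambda^{-\gamma'}$ is a positive supersolution for a large fixed $\gamma'$. So $\psi>0$ by Sturm comparison.

We solve $\lambda^2\Delta_zw+\mu w=g$ with $w(0)=0$, by integrating
$$\big(\rho^q\psi^2(w/\psi)'\big)'=\rho^q\psi\lambda^{-2}g$$
from $\rho=0$. This solution operator preserves positivity. The function $\lambda^{-\gamma}-\psi$ vanishes at $0$, and by (8) its right side is at least $\frac12c_1\lambda^{-\gamma}$. Hence $\lambda^\gamma|w|\le2c_1^{-1}\sup\lambda^\gamma|g|$.

Now let $g$ lie in the range of $\Pi_j$ with $\lambda^\gamma|g|\le1$. We have found a solution with $\lambda^\gamma|w|\le C4^{-j}$. The equation then gives $|\lambda^2\Delta_zw|\le C\lambda^{-\gamma}$. Since $\rho/\lambda$ is increasing,
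$$|w_\rho|\le C\rho^{-q}\int_0^\rho t^q\lambda(t)^{-2-\gamma}\,dt\le\frac{C\rho\,\lambda^{-2-\gamma}}{q-1-\gamma}.$$
So $D_0w$, and with it $D_2w$, is at most $C\lambda^{-\gamma}$. Interpolating between the bounds for $w$ and $w_{\rho\rho}$ on intervals of length $2^{-j}\lambda$ gives $|D_1w|\le C2^{-j}\lambda^{-\gamma}$. Summing over $j$ proves the claim.

*Step 3: the nonlinear problem.* By Step 1,
$$\mathcal E(w)=\mathcal E(0)+(\mathcal L+\lambda^2\Delta_z)w+Q(w),\qquad|\mathcal E(0)|_k\le Cq^{-1/2}.$$
Here $Q(0)=0$, and for small $w,w'$ the algebra property gives
$$|Q(w)-Q(w')|_k\le C\big(q^{-1/2}+\|w\|+\|w'\|\big)\|w-w'\| .$$
For large $q$, the contraction principle gives a solution of $\mathcal E(w)=0$ with $\|w\|\le Cq^{-1/2}$.

This solution is locally $C^{1,1}$ on $L\times\mathbb R^{q+1}$, including at $z=0$. It is therefore smooth, by the regularity theory for the minimal surface equation. Lifting it to $L'$ gives a two-sided minimal immersion of $M$. The induced metric is comparable to $\lambda^2g_{L'}+|dz|^2$, so it is complete.

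*Step 4: the supersolution.* In the directions of $L'$ and of $\rho$, the second fundamental form of $M$ is $O(\lambda^{-1})$. The other $q$ principal curvatures are bounded by
$$\rho^{-1}\big|(\lambda Y)_\rho\cdot\mathbf n\big|=(q\lambda)^{-1}\big|\big(\tfrac12Y+(D_0w)\nu\big)\cdot\mathbf n\big|\le C(q\lambda)^{-1}.$$
Hence $|A|^2\le C_*\lambda^{-2}$, with $C_*$ independent of $q$.

Since $M$ is minimal, $\Delta_M|z|^2\ge2q$. Thus $\Delta_M\lambda^2\ge1$ and $|\nabla\lambda^2|^2\le2\lambda^2/q$. Let $u=\lambda^{-2\kappa}$ with $\kappa=2C_*$. For $q\ge4(\kappa+1)$ we get
$$\Delta_Mu\le-\kappa\Big(1-\frac{2(\kappa+1)}q\Big)\lambda^{-2}u\le-C_*\lambda^{-2}u\le-|A|^2u .$$
q.e.d.

A positive supersolution implies stability [FS]. It pulls back to every covering of $M$ and to the products $M\times\mathbb R^j$, so these are stable too.

We can now prove Theorem 2. The complex $X$ is a homotopy retract of a closed connected manifold $X'$, for instance the double of a regular neighborhood of $X$ in a Euclidean space. Embed $X'$ in a sphere $S^d$, and regard $S^d$ as an equatorial subsphere of $S^k$. There is a number $\rho_0>0$, independent of $k$, such that the tube of radius $2\rho_0$ about $X'$ in $S^k$ is embedded. Let $Z$ be the boundary of the tube of radius $\rho_0$, and let $n_Z$ be its unit normal in $S^k$. A constant vector orthogonal to $S^d$ gives a section of the sphere bundle $Z\to X'$. So $X'$ is a retract of $Z$.

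Write the curve $\mathsf c$ of Lemma 1 in polar coordinates as $R\,(\cos(\frac\pi4+\vartheta),\sin(\frac\pi4+\vartheta))$. Then $\max|\vartheta|=O(m^{-1/2})$, and we fix $m$ so large that $\max|\vartheta|<\rho_0$. Define
$$N=\big\{R\,(\cos\vartheta\ \xi+\sin\vartheta\ n_Z(\xi)):\ \xi\in Z,\ (R,\vartheta)\in\mathsf c\big\}.$$
This is a closed hypersurface diffeomorphic to $Z\times S^1$.

For fixed $\xi$, we obtain a copy of $\mathsf c$ in the plane spanned by $\xi$ and $n_Z(\xi)$. The derivatives along $Z$ are orthogonal to this plane. So the normal of $N$ along the copy is the normal of the plane curve. The same is true of $T$ along its meridian. An orthogonal map taking one plane to the other therefore makes $\hat T$ tangent to $N$ along this curve. Thus $N$ satisfies the hypothesis of Lemma 4.

Let $L_0$ and $L$ be as in Lemmas 4 and 5. Since $\dim X'<k$, the map $X\to X'\to N$ can be deformed to miss the discs used in the connected sums. This gives a map $X\to L_0\subset L$. In the other direction, fold $L$ onto $L_0$, map each added summand into the disc it replaced, and continue by $N\to X'\to X$. The composition $X\to L\to X$ is homotopic to the identity. In particular $\pi_1(X)$ injects into $\pi_1(L)$, through $\pi_1(L_0)$.

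Let $L'$ be the covering of $L$ given by this subgroup. The map from $X$ lifts to $L'$ and induces an isomorphism on $\pi_1$. Lemma 5 makes $L'\times\mathbb R^{q+1}$ a complete oriented stable minimal hypersurface. Products with $\mathbb R^j$ give all higher dimensions. This proves Theorem 2.

By a theorem of Higman [Hi], there is a finitely presented group which contains every recursively presented group, and so every finitely presented group. Apply Theorem 2 to a presentation complex of this group, and let $n_0$ be the resulting dimension. The coverings of $M$ are complete, oriented and stable, and they realize all subgroups of $\pi_1(M)$. This proves Theorem 1.

The same group contains a free group of rank two, so it is not amenable. Lyons and Sullivan [LS] proved that a normal covering of a Riemannian manifold with non-amenable deck group carries a non-constant bounded harmonic function. Applying this to the universal cover of $M$ proves Theorem 3.
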